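# A Yudovich theorem for the two-dimensional compressible Euler equations, with the sharp acoustic exponent

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove local existence, uniqueness and stability for the 2D barotropic Euler equations when the vorticity is merely in $L^2\cap L^\infty$. The log-density and the divergence of the velocity are taken in $H^s\times H^{s-1}$ with $s>11/6$. Vortex patches of any shape are allowed, and $C^{1,\alpha}$ patch boundaries stay $C^{1,\alpha}$ for small $\alpha$. We show that $11/6$ cannot be lowered. The existence proof adapts Q. Wang's splitting of a compressible flow into a wave part and an elliptic part.

## 1. Introduction

We consider
$$\partial_t\rho+\operatorname{div}(\rho v)=0,\qquad \partial_t(\rho v)+\operatorname{div}(\rho v\otimes v)+\nabla p(\rho)=0, \tag{1}$$
where $p\in C^\infty(0,\infty)$ and $p'>0$. Unless stated otherwise, $x\in\mathbb R^2$. Put
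$$\varrho=\log\rho,\quad h=\int_1^\rho \frac{p'(r)}r\,dr,\quad b=b(h)=p'(\rho),\quad a=\operatorname{div}v,\quad \omega=\operatorname{curl}v .$$
Write $D_t=\partial_t+v\cdot\nabla$ and $\partial=(\partial_t,\nabla)$. Regular solutions satisfy
$$D_th=-ba,\qquad D_tv=-\nabla h,\qquad D_t\varrho=-a,\qquad D_t\omega=-a\omega. \tag{2}$$

For incompressible flow, Yudovich [Y] proved existence and uniqueness for $\omega_0\in L^1\cap L^\infty$. Chemin [Ch] and Bertozzi–Constantin [BeC] proved that vortex patches keep their boundary regularity. Since $\omega/\rho$ is transported by (2), one may ask whether these theorems hold, locally in time, for compressible flow.

The obstacle is the wave equation for sound. Its coefficients contain $v$, which is only log-Lipschitz. Its source contains $\partial_iv^j\partial_jv^i$, which has no positive Sobolev regularity. To bound $a$ in $L^1_tL^\infty_x$ directly by Strichartz estimates, one would need about $3/4$ of a derivative on that source even with constant coefficients.

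### Previous results

- The classical theory [K, M] requires $(\varrho_0,v_0)\in H^s$ with $s>2$.
- For irrotational flow, Tataru [T] reached $s>11/6$ and Smith–Tataru [ST2] reached $s>7/4$. An–Chen–Yin [ACY] proved ill-posedness in $H^{7/4}$.
- With vorticity, the best result I know is due to H. Zhang [Z2], improving [Z1]. It assumes $(\varrho_0,v_0)\in H^{7/4+}$, $\omega_0/\rho_0\in H^{3/2}$ and $\nabla(\omega_0/\rho_0)\in L^8$.
- In 3D, following Disconzi–Luo–Mazzone–Speck [DLMS] and Wang [W], Andersson–Zhang [AZ] treat $(\varrho_0,v_0)\in H^{2+}$ with vorticity in $H^2$.

In all these existence theorems the vorticity is Hölder continuous. Constructions of piecewise smooth flows, such as [CS], need a smooth interface and compatibility conditions. Dutrifoy–Hmidi [DH] obtain incompressible Yudovich solutions and patches as low Mach number limits, but they regularize the data of the compressible problem. I know of no earlier existence and uniqueness theorem for (1) with general bounded vorticity.

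### Results

A *bounded entropy solution* is a weak solution of the Cauchy problem for (1) with $(\varrho,v)\in L^\infty$ that satisfies
$$\partial_t\big(\tfrac12\rho|v|^2+H(\rho)\big)+\operatorname{div}\big((\tfrac12\rho|v|^2+H(\rho)+p)v\big)\le0,\qquad H(\rho)=\rho h-p(\rho).$$
The initial data are included in all the weak formulations. By the chain rule, every solution with $(\varrho,v)\in L^\infty\cap H^1_{\rm loc}([0,T]\times\mathbb R^n)$ is a bounded entropy solution.

**Theorem 1 (bounded vorticity).** Let $11/6<s'<s<2$, $\alpha=s'-11/6$ and $M>0$. There is $T=T(M,s,s',p)>0$ such that the following holds whenever
$$\|\varrho_0\|_{H^s}+\|\operatorname{div}v_0\|_{H^{s-1}}+\|v_0\|_{L^\infty}+\|\omega_0\|_{L^2\cap L^\infty}\le M. \tag{3}$$

(a) There is a solution of (1) on $[0,T]$ with $v\in L^\infty$ and
$$(\varrho,a)\in C_t(H^{s'}\times H^{s'-1}),\qquad \omega\in L^\infty_t(L^2\cap L^\infty),\qquad (\partial\varrho,a)\in L^4_tC^\alpha .$$
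These norms are bounded in terms of $M,s,s',p$. The velocity has a unique flow $\Psi_t$, which transports $\omega/\rho$.

(b) This is the only bounded entropy solution with these data. More generally, every bounded entropy solution $(\tilde\varrho,\tilde v)$ satisfies, for a.e. $t\le T$,
$$\|(\tilde\varrho-\varrho,\tilde v-v)(t)\|_{L^2(e^{-|x|}dx)}\le C\|(\tilde\varrho_0-\varrho_0,\tilde v_0-v_0)\|^\theta_{L^2(e^{-|x|}dx)} . \tag{4}$$
Here $C,\theta>0$ depend only on $M,s,s',p$ and $\|(\tilde\varrho,\tilde v)\|_{L^\infty}$.

Finite energy is not assumed. Thus every $\omega_0\in L^1\cap L^\infty$ is allowed, since its Biot–Savart velocity is bounded.

**Theorem 2 (vortex patches).** In Theorem 1, suppose $\omega_0=f\mathbf 1_O$, where $O$ is a bounded $C^{1,\alpha}$ domain and $f\in W^{1,6}_{\rm loc}(\mathbb R^2)$, for example $f=1$ or $f=\rho_0$. Then $\nabla v\in L^4(0,T;L^\infty)$, and $\Psi_t(O)$ is a $C^{1,\alpha}$ domain for every $t\le T$.

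**Theorem 3 (sharpness).** Let $n\in\{2,3\}$ and $0<\gamma\le1/3$, and put
$$s_*=\frac32+\frac{(n-1)(1+\gamma)}4,\qquad m_*=\frac{n+1}2-\frac{4\gamma}{1+\gamma}.$$
There are bounded, compactly supported data $(\varrho_0,v_0)$ on $\mathbb R^n$, with continuous vorticity, such that:

- $(\varrho_0,\operatorname{div}v_0)\in H^s\times H^{s-1}$ for all $s<s_*$, and $\omega_0\in H^m$ for all $m<m_*$;
- every bounded entropy solution with these data satisfies, for some $c>0$,
$$\|\operatorname{div}v(t)\|_{L^\infty}\ge \frac{c}{t\log(1/t)}\quad\text{for a.e. small }t>0 .$$

In particular, no such solution has $\operatorname{div}v\in L^1(0,T;L^\infty)$, for any $T>0$.

For $n=2$ and $\gamma=1/3$ we get $s_*=11/6$. So for solutions with $\operatorname{div}v\in L^1L^\infty$, the threshold with bounded vorticity is exactly $11/6$, strictly above the irrotational threshold $7/4$. The endpoint $s=11/6$ is not treated here, nor is the question of whether the arbitrarily small loss $s-s'$ can be removed.

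Theorem 3 has a by-product in 3D. For $\gamma=\sqrt{17}-4$ we get $s_*=m_*+\frac12=\sqrt{17}/2$. Wang [W] conjectured well-posedness for $(\varrho_0,v_0)\in H^s$ and $\omega_0\in H^{s-1/2}$ with any $s>2$. This fails for $2<s<\sqrt{17}/2$ if solutions are required to satisfy $\nabla v\in L^2L^\infty$, as in her theorem.

### Method

Wang's key idea in [W] is to remove a rough vortical source from a wave equation by subtracting the solution of an elliptic equation. This leaves two material derivatives of the elliptic part as the new source. Writing the wave equation as a first-order system reduces these to one.

She applies this to the linear source $\operatorname{curl}\omega$ in the equation for $v$. We apply it to the quadratic source in the equation for $h$, separately at each frequency $2^k$, and we count the sound waves of frequency below $2^k$ as part of the vortical velocity. No derivative of $\omega$ is ever needed. The log-Lipschitz coefficients are handled by a decreasing regularity index, as in Bahouri–Chemin [BaC] and Colombini–Lerner [CL].

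Theorem 3 realizes the waveguides of Smith–Sogge [SS] and Smith–Tataru [ST1] as thin shear jets.

## 2. Tools

Write $\|\cdot\|_r$ for the $L^r_x$ norm. Let $S_k$ be a standard smooth frequency cutoff, with symbol equal to $1$ for $|\xi|\le2^k$ and $0$ for $|\xi|\ge2^{k+1}$. Put $P_0=S_0$ and $P_k=S_k-S_{k-1}$ for $k\ge1$.

Let $J_k$ be convolution with $2^{2k}\kappa(2^kx)$, where $\kappa\ge0$ is Schwartz, $\int\kappa=1$, and $\hat\kappa$ is supported in $|\xi|\le1/8$.

For $\sigma$ in a compact subset of $[5/6,1)$, put
$$\|f\|_{B^\sigma}=\sup_{k\ge0}2^{k\sigma}\|P_kf\|_2\approx\|f\|_2+\sup_{0<|y|\le1}|y|^{-\sigma}\|f(\cdot+y)-f\|_2 .$$
Bernstein's inequality gives $B^\sigma\subset L^2\cap L^6$. The finite difference norm and Hölder's inequality then give
$$\|gf\|_{B^\sigma}\lesssim(\|g\|_\infty+\|\nabla g\|_6)\|f\|_{B^\sigma},\qquad \|f^2\|_{B^\sigma}\lesssim\|f\|_\infty\|f\|_{B^\sigma}. \tag{5}$$

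We need a form of Calderón's commutator estimate.

**Lemma 4.** Let $\mathsf M$ be a Fourier multiplier whose symbol satisfies $|\nabla^jm(\xi)|\le C_j|\xi|^{-j}$ for all $j$. If $v$ is bounded, then for $(r,r_1)=(3,6)$ or $(2,3)$,
$$\|[v\cdot\nabla,\mathsf M]f\|_r\lesssim\|\nabla v\|_6\|f\|_{r_1}.$$

*Proof.* The Coifman–Meyer theorem [CM] says that a bilinear multiplier whose symbol has $j$-th derivatives $O((|\xi|+|\zeta|)^{-j})$ maps $L^6\times L^{r_1}$ to $L^r$. By cutting off and mollifying, we may assume that $v$ is Schwartz.

Let $\xi$ and $\zeta$ be the frequencies of $v^j$ and $f$. The commutator has symbol $i\zeta_j(m(\zeta)-m(\xi+\zeta))$. Split it with a homogeneous cutoff $\chi$ equal to $1$ for $|\xi|\le|\zeta|/4$ and $0$ for $|\xi|\ge|\zeta|/2$.

On the support of $\chi$, write $m(\zeta)-m(\xi+\zeta)=-\xi\cdot\int_0^1\nabla m(\zeta+\tau\xi)\,d\tau$. This part is a Coifman–Meyer operator applied to $(\nabla v,f)$. The other part is $\Pi(\nabla v,\mathsf Mf)-\mathsf M\Pi(\nabla v,f)$, where $\Pi$ has the Coifman–Meyer symbol $(1-\chi)\xi_l\zeta_j/|\xi|^2$. Finally, $\mathsf M$ is bounded on $L^r$ and $L^{r_1}$. ∎

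For a vector field $w$ and a function $\beta>0$, put $D_w=\partial_t+w\cdot\nabla$ and
$$\mathcal P_{w,\beta}=\partial_t^2+2w\cdot\nabla\partial_t+(w^iw^j-\beta\delta^{ij})\partial_i\partial_j=D_w^2-\beta\Delta-(D_ww)\cdot\nabla . \tag{6}$$

**Theorem A (Tataru [T]).** Suppose $|w|+\beta+\beta^{-1}\le C_0$. Suppose the coefficients $g$ of $\mathcal P_{w,\beta}$ satisfy $|I|\,\|\partial^2g\|_{L^1(I;L^\infty)}\le1$ on a time interval $I$. If $4<q<\infty$ and $2/q+1/r=1/2$, then
$$\big\||\nabla|^{\frac1q+\frac2r}\phi\big\|_{L^q(I;L^r)}\le C(C_0,q)\big(\|\partial\phi\|_{L^\infty(I;L^2)}+\|\mathcal P_{w,\beta}\phi\|_{L^1(I;L^2)}\big).$$

The hypothesis implies $\|\partial g\|_{L^1(I;L^\infty)}\lesssim1$, so the divergence and nondivergence forms of the operator are interchangeable here.

The next lemma combines Tataru's subdivision argument with Wang's first-order formulation.

**Lemma 5.** Let $T\le1$ and $\lambda\ge2$. Let $w,\beta$ be smooth, with bounded derivatives and spatial Fourier support in $|\xi|\le\lambda$, and with $|w|+\beta+\beta^{-1}\le C_0$. Put $\mu(t)=\|\partial(w,\beta)(t)\|_\infty$ and $\Lambda=\int_0^T\mu$. Suppose $U,V\in C^1_tH^\infty$ solve
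$$D_wU=V+F,\qquad D_wV=\beta\Delta U+G. \tag{7}$$
Then $\mathsf e=\big(\int V^2+\beta|\nabla U|^2\big)^{1/2}$ satisfies
$$\mathsf e'\le C\mu\,\mathsf e+C\|(\nabla F,G)\|_2. \tag{8}$$
If $U,V,F,G$ have Fourier support in $\lambda/4\le|\xi|\le4\lambda$, then for every $\varepsilon>0$,
$$\|(\nabla U,V)\|_{L^4L^\infty}\le C_\varepsilon e^{C\Lambda}\lambda^{5/6+\varepsilon}\big(\mathsf e(0)+\|(\nabla F,G)\|_{L^1L^2}\big). \tag{9}$$
Here $C$ depends only on $C_0$, and $C_\varepsilon$ only on $C_0$ and $\varepsilon$.

*Proof.* For (8), differentiate $\mathsf e^2$ and integrate by parts.

For (9), let $\tilde P$ be a smooth annular cutoff equal to $1$ on $\lambda/4\le|\xi|\le4\lambda$. By Duhamel's formula for the system (7), it suffices to bound $\tilde P(\nabla U,V)$ on $[t_0,T]$ when $F=G=0$, the data at $t_0$ have frequency at most $4\lambda$, and $\mathsf e(t_0)=1$. In this proof, $\lesssim$ absorbs factors $e^{C\Lambda}$.

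Bernstein's inequality gives $\|\nabla^j(w,\beta)\|_\infty\le C_j\lambda^{j-1}\min(\mu,\lambda)$ for $j\ge1$. Differentiating (7) and applying (8) inductively, we get
$$\|\nabla^j(\nabla U,V)\|_{L^\infty L^2}\lesssim\lambda^j,\qquad j=0,1,2.$$
Moreover,
$$(D_w^2-\beta\Delta)U=0,\qquad (D_w^2-\beta\Delta)V=(D_w\beta)\Delta U+\beta[D_w,\Delta]U.$$
By (6) and (7), both $\phi=U$ and $\phi=\lambda^{-1}V$ therefore satisfy
$$\|\partial\phi\|_{L^\infty L^2}+\lambda^{-1}\|\nabla\partial\phi\|_{L^\infty L^2}+\|\mathcal P_{w,\beta}\phi\|_{L^1L^2}\lesssim1.$$

Extend $w,\beta$ evenly and $2T$-periodically in time. Mollify them in space-time at scale $\lambda^{-2/3}$ with a nonnegative kernel. Let $\tilde{\mathcal P}$ be the resulting operator (6), with coefficients $\tilde g$. On $[0,T]$,
$$\|g-\tilde g\|_{L^1L^\infty}\lesssim\lambda^{-2/3},\qquad\|\partial^2\tilde g\|_{L^1L^\infty}\lesssim\lambda^{2/3}.$$
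Hence $\|\tilde{\mathcal P}\phi\|_{L^1L^2}\lesssim\lambda^{1/3}$. We can thus divide $[t_0,T]$ into $\lesssim\lambda^{1/3}$ intervals $I$ on which
$$|I|\le\lambda^{-1/3},\qquad\|\partial^2\tilde g\|_{L^1(I;L^\infty)}\le\lambda^{1/3},\qquad\|\tilde{\mathcal P}\phi\|_{L^1(I;L^2)}\le1.$$
Theorem A and Bernstein's inequality give $\lambda\|\tilde P\phi\|_{L^q(I;L^\infty)}\lesssim\lambda^{1-1/q}$. Summing $q$-th powers gives $\lambda\|\tilde P\phi\|_{L^qL^\infty}\lesssim\lambda^{1-2/(3q)}$. Take $q$ close to $4$ and use Hölder's inequality in time. ∎

## 3. The a priori estimate

Call a solution *smooth* if $v$ is bounded and $\varrho,\nabla v\in C_tH^\infty$. Put $\sigma_0=s-1$ and $\varepsilon=(s-s')/4$, and define
$$L(t)=1+\|\nabla h(t)\|_\infty+\|a(t)\|_\infty,\qquad \ell(t)=\int_0^tL .$$

**Proposition 6.** There is $T\in(0,1]$ such that every smooth solution on $[0,T']\subset[0,T]$ with data satisfying (3) obeys
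$$\|(\varrho,v)\|_{L^\infty_{t,x}}+\|\omega\|_{L^\infty(L^2\cap L^\infty)}+\|(\partial h,a)\|_{L^\infty B^{\sigma_0-\varepsilon}\cap L^4C^\alpha}\le C .$$
Both $T$ and $C$ depend only on $M,s,s',p$.

*Proof.* We will choose constants $A,K,\delta,T$ in this order, with $\delta\le\min(1,\varepsilon/K)$. Put
$$\sigma=\sigma(t)=\sigma_0-K\ell(t),\qquad E(t)=\|\partial h(t)\|_{B^{\sigma(t)}}.$$
We will have $E(0)<A$. By continuity, it suffices to assume
$$E\le A,\qquad \ell\le\delta \tag{10}$$
on a time interval starting at $0$, and to improve both bounds by a factor $2$.

Under (10), $\sigma\in[\sigma_0-\varepsilon,\sigma_0]\subset(5/6,1)$. Constants $C$ depend only on $M,s,s',p$. Constants $C_A$ may also depend on $A$.

**Step 1: basic bounds.** Since $\ell\le1$, the equations (2) give
$$\|(\varrho,v,b,b^{-1})\|_\infty+\|\omega\|_{L^2\cap L^\infty}\le C,\qquad |a|\le C|\partial h|\le CL.$$
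The Calderón–Zygmund inequality, the embedding $B^\sigma\subset L^2\cap L^6$, and (5) applied to $a=-(\partial_th+v\cdot\nabla h)/b$ give
$$\|(\nabla v,\partial h)\|_{L^2\cap L^6}+\|a\|_{B^\sigma}\le C_A. \tag{11}$$
At $t=0$, (3) gives $\|(\nabla v,\nabla h)\|_{L^2\cap L^6}\le C$. Then (5), with $\nabla h=b\nabla\varrho$ and $\partial_th=-v\cdot\nabla h-ba$, gives $E(0)\le C$.

Since $|v|+|\omega|+|a|\le CL$, we have $\|\nabla P_lv\|_\infty\le CL$ for all $l\ge0$. So each $g\in\{v,\,v\otimes v,\,b\}$ satisfies
$$|g(x+y)-g(x)|\le CL|y|\log(e+|y|^{-1}).$$
Estimating the convolution kernels, we get for $k\ge1$
$$\|g-J_kg\|_\infty+2^{-k}\|\nabla J_kg\|_\infty+\|[P_k,g]\|_{L^2\to L^2}\le Ck2^{-k}L. \tag{12}$$

Fix $k\ge1$, and put $w=J_kv$ and $\beta=J_kb$. Since $\partial_tv=-\operatorname{div}(v\otimes v)+av-\nabla h$ and $|\partial_tb|\le CL$,
$$|w|+\beta+\beta^{-1}\le C,\qquad\|\partial(w,\beta)\|_\infty\le CkL. \tag{13}$$
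Call a function an *error* if its $L^2$ norm at each time is at most $C_AkL2^{-k\sigma}$.

**Step 2: localizing the wave equation.** Let $\mathcal Q(u,\tilde u)=\partial_iu^j\partial_j\tilde u^i$, a symmetric bilinear form. By (2), $D_ta=-\Delta h-\mathcal Q(v,v)$. Applying $D_t$ to $D_th=-ba$ and using (6) gives
$$\mathcal P_{v,b}h=b\,\mathcal Q(v,v)+\mathcal R,\qquad\mathcal R=bb'a^2+|\nabla h|^2. \tag{14}$$
By (5) and (11), $P_k\mathcal R$ is an error. By (11) and (12), so is $P_k(b\mathcal Q(v,v))-\beta P_k\mathcal Q(v,v)$.

The commutator $[P_k,\mathcal P_{v,b}]h$ is a sum of terms $[P_k,g]\nabla f$, with $g$ as in (12) and $f$ a component of $\partial h$. By the frequency supports,
$$[P_k,g]\nabla f=[P_k,g]\nabla S_{k+2}f+\sum_{l\ge k+3}P_k\big((g-J_lg)\nabla P_lf\big).$$
By (12), its $L^2$ norm is at most
$$C_AL\Big(k2^{-k}2^{k(1-\sigma)}+\sum_{l>k}l2^{-l\sigma}\Big),$$
so it is an error. By (6), (12) and (13), $(D_w^2-\beta\Delta-\mathcal P_{v,b})P_kh$ is also an error. Therefore
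$$(D_w^2-\beta\Delta)P_kh=\beta P_k\mathcal Q(v,v)+\text{error}. \tag{15}$$

**Step 3: splitting the velocity.** Write $v=\eta+z$, where
$$z=\sum_{l>k}z_l,\qquad z_l=\nabla\Delta^{-1}P_la .$$
Then $\partial_i\eta=\mathsf M_k\partial_iv$, where $\mathsf M_k=I-(1-S_k)\nabla\Delta^{-1}\operatorname{div}$ satisfies the hypothesis of Lemma 4 uniformly in $k$. In particular $\|\nabla\eta\|_{L^2\cap L^6}\le C_A$. Summing dyadic blocks also gives
$$\|\nabla S_l\eta\|_\infty+\|\nabla S_lv\|_\infty\le ClL\qquad(l\ge1). \tag{16}$$
By the frequency supports,
$$P_k\big(\mathcal Q(v,v)-\mathcal Q(\eta,\eta)\big)=\sum_{l>k}P_k\mathcal Q\big(z_l,S_{l+2}(v+\eta)\big).$$
By (11) and (16), the norm of this sum is at most $C_AL\sum_{l>k}l2^{-l\sigma}$, so it is an error. Thus (15) holds with $\mathcal Q(\eta,\eta)$ in place of $\mathcal Q(v,v)$.

**Step 4: the elliptic part.** Define
$$Z=\Delta^{-1}P_k\mathcal Q(\eta,\eta).$$
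Since $\|\mathcal Q(\eta,\eta)\|_{L^2\cap L^3}\le C_A$,
$$\|\nabla Z\|_2\le C_A2^{-k},\qquad\|\nabla Z\|_\infty\le C_A2^{-k/3}. \tag{17}$$
At $t=0$ these bounds hold with $C$ in place of $C_A$.

The main point is that **$\nabla D_wZ$ is an error**. To prove it, start from $D_t\partial_iv=-\nabla\partial_ih-\partial_iv\cdot\nabla v$. Since $\mathsf M_k\nabla=S_k\nabla$,
$$D_t\partial_i\eta=-S_k\nabla\partial_ih+R_i,\qquad R_i=[v\cdot\nabla,\mathsf M_k]\partial_iv-\mathsf M_k(\partial_iv\cdot\nabla v).$$
Lemma 4 gives $\|R_i\|_3\le C\|\nabla v\|_6^2\le C_A$. Now
$$P_kD_t\mathcal Q(\eta,\eta)=-2P_k\mathcal Q(S_k\nabla h,S_{k+2}\eta)+2P_k(R_i^j\partial_j\eta^i).$$
Using (16), $\|\nabla^2S_kh\|_2\le C_A2^{k(1-\sigma)}$ and $\|\nabla\eta\|_6\le C_A$, we obtain
$$\|P_kD_t\mathcal Q(\eta,\eta)\|_2\le C_AkL2^{k(1-\sigma)}.$$
Next,
$$D_t\nabla Z=\nabla\Delta^{-1}P_kD_t\mathcal Q(\eta,\eta)+[v\cdot\nabla,\nabla\Delta^{-1}P_k]\mathcal Q(\eta,\eta).$$
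The first term is an error by the preceding bound. The second has norm at most $C_A2^{-k}$, by Lemma 4 applied to $2^k\nabla\Delta^{-1}P_k$. Finally,
$$\partial_iD_wZ=D_t\partial_iZ+(w-v)\cdot\nabla\partial_iZ+\partial_iw\cdot\nabla Z,$$
and the last two terms are errors by (12), (13) and (17). This proves the claim.

Now set
$$U=P_kh+Z,\qquad V=D_wP_kh,\qquad F=D_wZ,\qquad G=D_wV-\beta\Delta U.$$
These functions solve (7) and have Fourier support in $2^{k-2}\le|\xi|\le2^{k+2}$. In $G$, the term $\beta\Delta Z$ cancels the source $\beta P_k\mathcal Q(\eta,\eta)$. We have shown that
$$\|(\nabla F,G)\|_2\le C_AkL2^{-k\sigma}. \tag{18}$$
We also have the pointwise bound
$$|P_k\partial h|\le C(|\nabla U|+|V|+|\nabla Z|). \tag{19}$$

**Step 5: improving the bound on $E$.** Let $y_k=2^{k\sigma(t)}\mathsf e$, with $\mathsf e$ as in Lemma 5. Then $y_k(0)\le C$. By (8), (13) and (18),
$$y_k'\le kL\big[(C-K\log2)y_k+C_A\big].$$
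Choose $K$ so that $K\log2=C+C_A$, with the constants of this inequality. Then $y_k\le\max(y_k(0),1)$. By (17) and (19),
$$2^{k\sigma}\|P_k\partial h\|_2\le C_1+C_A2^{-k(1-\sigma_0)}\qquad(k\ge1), \tag{20}$$
where $C_1\ge E(0)$ is independent of $A$.

For low frequencies, write $g\nabla f=\nabla(gf)-f\nabla g$ in (14) and use (11). This gives $\|\partial_tP_k\partial h\|_2\le C_A2^k$ for all $k\ge0$. Hence
$$2^{k\sigma}\|P_k\partial h\|_2\le C_1+C_A4^kT. \tag{21}$$
Set $A=2(C_1+1)$. Choose $k_0\ge1$ so that the last term of (20) is at most $1$ for $k\ge k_0$. Require $T$ to be so small that the last term of (21) is at most $1$ for $k\le k_0$. Then $E\le A/2$.

**Step 6: improving the bound on $\ell$.** By (13), $\Lambda\le Ck\delta$ in Lemma 5. Fix $\delta\le\min(1,\varepsilon/K)$ so small that $e^{C\Lambda}\le2^{k\varepsilon}$. Then (9) and (17)–(19) give
$$\|P_k\partial h\|_{L^4L^\infty}\le C_A\big(2^{k(5/6+2\varepsilon)}2^{-k(\sigma_0-\varepsilon)}+2^{-k/3}\big)\le C_A2^{-k(\alpha+\varepsilon)}.$$
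The block $k=0$ is controlled by (11). Summing, we get $\|\partial h\|_{L^4C^\alpha}\le C_A$. By (11), $v$ and $b^{-1}$ are bounded in $C^{2/3}$, so $\|a\|_{L^4C^\alpha}\le C_A$ as well. Therefore $\ell\le C_AT^{3/4}\le\delta/2$ for small $T$. ∎

## 4. Proof of Theorem 1

### Relative energy

We use the method of Dafermos [Da] and DiPerna [Di], in dimension $n=2$ or $3$. Let $(\rho,v)$ be a bounded entropy solution. Let $(\bar\varrho,\bar v)\in L^\infty\cap H^1_{\rm loc}([0,T]\times\mathbb R^n)$ be any pair, with residuals
$$r_1=(\partial_t+\bar v\cdot\nabla)\bar h+b(\bar h)\operatorname{div}\bar v,\qquad r_2=(\partial_t+\bar v\cdot\nabla)\bar v+\nabla\bar h.$$
Since $H'=h$, the relative energy density can be written in two ways:
$$\begin{aligned}\mathfrak e&=\tfrac12\rho|v-\bar v|^2+H(\rho)-H(\bar\rho)-\bar h(\rho-\bar\rho)\\&=\big(\tfrac12\rho|v|^2+H(\rho)\big)-\rho v\cdot\bar v+\rho\big(\tfrac12|\bar v|^2-\bar h\big)+\bar p ,\end{aligned}$$
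where $\bar p=p(\bar\rho)$. Since $H''>0$, we have $\mathfrak e\approx|\varrho-\bar\varrho|^2+|v-\bar v|^2$.

Add the energy inequality, the momentum equation multiplied by $-\bar v$, and the mass equation multiplied by $\frac12|\bar v|^2-\bar h$. These multiplications are legitimate because all densities and fluxes are bounded, so compactly supported $W^{1,1}$ test functions are allowed. The result is
$$\begin{aligned}\partial_t\mathfrak e+\operatorname{div}\mathfrak j\le{}&-\rho\,(v-\bar v)\otimes(v-\bar v):\nabla\bar v-\big(p-\bar p-p'(\bar\rho)(\rho-\bar\rho)\big)\operatorname{div}\bar v\\&-(\rho-\bar\rho)r_1-\rho(v-\bar v)\cdot r_2,\end{aligned}$$
where $\mathfrak j=\mathfrak ev+(p-\bar p)(v-\bar v)$. In particular,
$$\partial_t\mathfrak e+\operatorname{div}\mathfrak j\le C|\nabla\bar v|\,\mathfrak e+C|(r_1,r_2)|\,\mathfrak e^{1/2},\qquad|\mathfrak j|\le C\mathfrak e. \tag{22}$$
Here $C$ depends only on $p$ and the sup norms of the two pairs.

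### Uniqueness and stability

Let $(\bar\varrho,\bar v)$ be an exact solution with the bounds in (a), and let $L,\ell$ refer to it. We follow Yudovich. The Calderón–Zygmund inequality gives $\|\nabla\bar v\|_r\le CrL$ for all $2\le r<\infty$.

Put $\mathcal E=\int\mathfrak e\,e^{-|x|}dx$. Since $\mathfrak e$ is bounded, Hölder's inequality gives
$$\int(1+|\nabla\bar v|)\,\mathfrak e\,e^{-|x|}dx\le CrL\,\mathcal E^{1-1/r}.$$
Let $y=\mathcal E/C_*$, with $C_*$ so large that $y\le e^{-2}$. At each time choose $r=\log(1/y)$. Testing (22) with $e^{-|x|}$ yields
$$y(t)\le y(0)+C\int_0^tL\,y\log(1/y)\,dt'\quad\text{for a.e. }t.$$
Osgood's lemma gives $y(t)\le y(0)^{\exp(-C\ell(t))}$. This proves (4), and hence (b).

### Existence

The data $J_k(\varrho_0,v_0)$ satisfy (3). They are smooth in the sense of Section 3, because $v_0\in L^\infty$ and $\omega_0,\operatorname{div}v_0\in L^2$ imply $\nabla v_0\in L^2$ by Liouville's theorem.

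The classical theory of symmetric hyperbolic systems [K, M], applied to $(h,\,v-J_kv_0)$, gives smooth solutions. Each continues as long as $(\varrho,v)$ stays bounded and $\int\|\nabla(h,v)\|_\infty\,dt$ stays finite. For $N=\|\nabla(h,v)\|_{H^2}$, the standard energy estimate and (16) give
$$N(t)\le CN(0)\exp\Big(C\int_0^t\|\nabla(h,v)\|_\infty\Big),\qquad\|\nabla(h,v)\|_\infty\le CL\log(e+N).$$
By Gronwall's inequality, $N$ stays finite as long as $\ell$ does. Proposition 6 therefore shows that all these solutions exist on $[0,T]$, with uniform bounds.

By (4), they converge in $C([0,T];L^2_{\rm loc})$. The limit solves (1) and inherits the bounds of Proposition 6. These pass from $\partial h$ to $\partial\varrho=\partial h/b$. Since $\partial_t(\varrho,v)\in L^\infty L^2$, the pair $(\varrho,a)$ is Lipschitz in time with values in $L^2\times H^{-1}$. As $\sigma_0-\varepsilon>s'-1$, interpolation gives continuity in $H^{s'}\times H^{s'-1}$.

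The velocities are bounded in $L^\infty C^{2/3}$, so they converge locally uniformly. The limit is log-Lipschitz with a constant in $L^4_t$. By Osgood's lemma it has a unique flow of homeomorphisms $\Psi_t$, and the approximate flows converge to it locally uniformly.

For smooth solutions, $\rho\,dx$ and $\omega\,dx$ are the push-forwards of their initial values by the flow. These identities pass to the limit, so $\omega/\rho$ is transported. ∎

## 5. Proof of Theorem 2

We adapt Chemin's method of tangent vector fields [Ch]. Write $C^{\alpha-1}=B^{\alpha-1}_{\infty,\infty}$. This is the dual of $W^{1-\alpha,1}$, and it contains $L^6$.

Write $O=\{\phi>0\}$, with $\phi\in C^{1,\alpha}(\mathbb R^2)$ and $\nabla\phi\ne0$ on $\partial O$. Let $X_0^1=\nabla^\perp\phi$. Let $X_0^2$ be a smooth field that vanishes near $\partial O$ and equals $(1,0)$ outside a thin neighbourhood of $\partial O$. Then $\max_i|X_0^i|\ge c>0$. Moreover,
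$$\operatorname{div}(\omega_0X_0^1)=\mathbf 1_O\,X_0^1\cdot\nabla f\in L^6,\qquad\omega_0X_0^2\in C^\alpha .$$
So $\operatorname{div}(\omega_0X_0)\in C^{\alpha-1}$ for both fields $X_0=X_0^i$.

This bound is uniform when $\omega_0$ is replaced by $J_k\omega_0$. Indeed, $[X_0,J_k]\omega_0$ has size $O(2^{-k\alpha})$, and its increments over $|y|\le2^{-k}$ are $O(|y|^\alpha+2^{k(1-\alpha)}|y|)$. It is therefore bounded in $C^\alpha$.

We now prove uniform bounds for the smooth solutions of Section 4. Put
$$W(t)=\int_0^t\|\nabla v\|_\infty,\qquad\mathcal L=L+\|a\|_{C^\alpha}.$$
By Proposition 6, $\mathcal L$ is bounded in $L^4_t$. Define $X=(\nabla\Psi_t\,X_0)\circ\Psi_t^{-1}$. Then $D_tX=X\cdot\nabla v$ and $\max_i|X^i|\ge ce^{-W}$.

For a test function $\zeta$,
$$\int\omega X\cdot\nabla\zeta\,dx=\int\omega(0)X_0\cdot\nabla(\zeta\circ\Psi_t)\,dx .$$
Composition with $\Psi_t$ has norm at most $Ce^{CW}$ on $W^{1-\alpha,1}$, by a change of variables in the double integral defining that norm. Hence
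$$\|\operatorname{div}(\omega X)\|_{C^{\alpha-1}}\le Ce^{CW}. \tag{23}$$

For $l\ge1$ we have $P_l\partial_jv=\partial_j\nabla^\perp\Delta^{-1}P_l\omega+\partial_j\nabla\Delta^{-1}P_la$. The commutators of $X$ with $P_l$ and with $\partial_j\nabla^\perp\Delta^{-1}P_l$ have norm at most $C2^{-l\alpha}\|X\|_{C^\alpha}$ on $L^\infty$. Therefore
$$P_l(X\cdot\nabla v)=\nabla^\perp\Delta^{-1}P_l\operatorname{div}(\omega X)+O\big(2^{-l\alpha}\|X\|_{C^\alpha}(W'+\mathcal L)\big).$$
With (23) and the trivial bound for $l=0$, this gives
$$\|X\cdot\nabla v\|_{C^\alpha}\le C(W'+\mathcal L)\|X\|_{C^\alpha}+Ce^{CW}. \tag{24}$$
Integration along the flow gives
$$e^{-W(t)}\|X(t)\|_{C^\alpha}\le\|X_0\|_{C^\alpha}+\int_0^te^{-W}\|X\cdot\nabla v\|_{C^\alpha}.$$
By (24) and Gronwall's inequality, $\|X\|_{C^\alpha}\le Ce^{CW}$.

Let $u=(1-S_N)v$. Then $X\cdot\nabla u=(1-S_N)(X\cdot\nabla v)+[S_N,X]\cdot\nabla v$, so
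$$\|X\cdot\nabla u\|_\infty\le C2^{-N\alpha}e^{CW}(W'+\mathcal L).$$
In two dimensions, $\nabla u$ is determined pointwise by $\operatorname{div}u$, $\operatorname{curl}u$ and the derivative of $u$ in one direction. Using the lower bound on $\max_i|X^i|$ and (16), we get
$$W'=\|\nabla v\|_\infty\le CNL+C2^{-N\alpha}e^{CW}(W'+\mathcal L).$$
Taking $N$ to be a large multiple of $1+W$ gives $W'\le C\mathcal L(1+W)$. Hence $W\le C$, $\|\nabla v\|_{L^4L^\infty}\le C$ and $\|X\|_{C^\alpha}\le C$ on $[0,T]$.

Parametrize each component of $\partial O$ by a curve $\Gamma_0$ with $\Gamma_0'=X_0^1(\Gamma_0)$. Then $\Gamma_t=\Psi_t\circ\Gamma_0$ has derivative $X^1(t,\Gamma_t)$, which is bounded in $C^\alpha$ and bounded away from zero. These bounds pass to the limit, and the limit flow is bi-Lipschitz. ∎

## 6. Proof of Theorem 3

Rescaling time and velocity, we may assume $b(0)=1$. Write $x=(x_1,y)$ with $y\in\mathbb R^{n-1}$. For a large integer $j$, set
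$$\lambda=2^{j^2},\quad R=2^j,\quad\Omega=\lambda^\gamma/R,\quad d=(\lambda\Omega)^{-1/2},\quad\mathcal A=2^j/j,\quad r=2^{-j/2}.$$
Then $1\le\Omega^2\le\lambda$ and $d^{-1}\le\lambda$. The quantities $R,\mathcal A,r$ are all $\lambda^{o(1)}$. Fix $\chi\in C_c^\infty(-1,1)$ equal to $1$ on $[-\frac12,\frac12]$.

**The jet.** Choose $\psi_0\in C_c^\infty(\{|y|<2\})$ with $\partial_{y_1}\psi_0=|y|^2/2$ for $|y|\le1$. Put
$$\psi(y)=\Omega^2(Rd)^3\psi_0\big(y/(Rd)\big),\qquad u=\partial_{y_1}\psi .$$
Thus $u=\frac12\Omega^2|y|^2$ for $|y|\le Rd$. With $e_2$ denoting the $y_1$-direction, define
$$v^{\rm jet}=(e_1\partial_{y_1}-e_2\partial_{x_1})\big[\chi(x_1/r)\psi(y)\big].$$
This field is divergence-free, is supported in $|x|\le2r$, and equals $u(y)e_1$ for $|x_1|\le r/2$. Since $Rd\le r$ and $\gamma\le1/3$,
$$\|\nabla u\|_\infty+\|\nabla v^{\rm jet}\|_\infty\lesssim\Omega^2Rd=R^{-1/2}\lambda^{(3\gamma-1)/2}\le2^{-j/2}. \tag{25}$$
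For $m\ge0$,
$$\|v^{\rm jet}\|_{H^{m+1}}\lesssim\Omega^2(Rd)^{\frac{n+1}2-m}=\lambda^{\frac{1+\gamma}2(m-m_*)+o(1)}. \tag{26}$$

**The trapped wave.** Use the variables $\tau=\Omega t$, $\Theta=\lambda(x_1-t)$ and $Y=y/d$. Fix a nonzero $\vartheta\in C_c^\infty(1,2)$, and put
$$\Phi=\operatorname{Re}\int\vartheta(\xi)\exp\Big(i\xi\Theta-\frac{\xi|Y|^2}2-\frac{i(n-1)\tau}2\Big)\,d\xi .$$
Direct differentiation gives
$$(\Delta_Y+2\partial_\Theta\partial_\tau+|Y|^2\partial_\Theta^2)\Phi=0. \tag{27}$$
The function $\Phi$ and all its derivatives are $O(\langle\Theta\rangle^{-N}e^{-|Y|^2/4})$ for every $N$, uniformly in $\tau$. By Plancherel's theorem, $\|\partial_\Theta\Phi\|_{L^2_{\Theta,Y}}$ is a positive constant.

Define
$$\varphi=\mathcal A\lambda^{-2}\,\Phi\,\chi(\Theta/\sqrt\lambda)\,\chi(|Y|/R),\qquad\mathcal N=\mathcal A\lambda^{-3/2}d^{(n-1)/2}=\lambda^{-s_*+o(1)}.$$
The cutoffs change $\Phi$ and its derivatives by $O(\lambda^{-10})$ in each Schwartz seminorm in $(\Theta,Y)$. With $D=\partial_t+u\,\partial_{x_1}$, our approximate solution is
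$$\bar h=-D\varphi,\qquad\bar v=u(y)e_1+\nabla\varphi .$$
On the support of $\varphi$ we have $D=-\partial_{x_1}+\mathcal T$, where $\mathcal T=\Omega(\partial_\tau+\frac12|Y|^2\partial_\Theta)$. Changing variables gives, uniformly in $t$ and for each $s\ge0$,
$$\begin{gathered}\|\nabla\varphi\|_2\approx\mathcal N,\qquad\|\varphi\|_1\lesssim\mathcal N^2/\mathcal A,\qquad\|(\bar h,\nabla\varphi)\|_{H^s}\lesssim\lambda^s\mathcal N,\\ \lambda\|(\bar h,\nabla\varphi)\|_\infty+\|(\nabla\bar h,\nabla^2\varphi)\|_\infty\lesssim\mathcal A .\end{gathered} \tag{28}$$

The residuals defined in Section 4 are
$$\begin{aligned}r_1&=(\Delta-D^2)\varphi+\nabla\varphi\cdot\nabla\bar h+(b(\bar h)-1)\Delta\varphi,\\ r_2&=(\nabla u\cdot\nabla\varphi)e_1-(\partial_{x_1}\varphi)\nabla u+(\nabla\varphi\cdot\nabla)\nabla\varphi .\end{aligned}$$
On the support of $\varphi$,
$$\Delta-D^2=\lambda\Omega\big(\Delta_Y+2\partial_\Theta\partial_\tau+|Y|^2\partial_\Theta^2\big)-\mathcal T^2 .$$
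By (27), $\|(\Delta-D^2)\varphi\|_2\lesssim(\Omega\lambda^{-10}+\Omega^2\lambda^{-1})\mathcal N\lesssim\mathcal N$. Together with (25) and (28), this gives
$$\|(r_1,r_2)\|_2\lesssim\mathcal A\mathcal N,\qquad\|\nabla\bar v\|_\infty\lesssim\mathcal A. \tag{29}$$

**The data.** Translate the pair $\big(\bar h(0),\,v^{\rm jet}+\nabla\varphi(0)\big)$ by $20\cdot2^{-j/2}e_1$. Let $(h_0,v_0)$ be the sum of these translates over $j\ge j_0$, with $j_0$ large. Their supports are disjoint.

By (25), the vorticities sum uniformly, so $\omega_0$ is continuous. By (26), $\omega_0\in H^m$ for $m<m_*$. By (28), $(h_0,\operatorname{div}v_0)\in H^s\times H^{s-1}$ for $s<s_*$. The data are bounded and $h_0$ is uniformly small. So $\varrho_0$ is a smooth function of $h_0$ that vanishes at $h_0=0$, and it also lies in $H^s$.

**The lower bound.** Let $(\rho,v)$ be a bounded entropy solution with these data. Fix a large $j$, and centre the coordinates at the $j$-th translate. The data agree with $(\bar h,\bar v)(0)$ on $|x|\le r/2$.

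Let $\mathcal K_t=\{|x|\le r/2-Ct\}$, with $C$ from (22). For $j$ large and $t\le2^{-j}=r^2$, this ball contains $\{|x|\le r/4\}$, and hence the support of $\varphi(t)$. Put $\mathcal E(t)=\int_{\mathcal K_t}\mathfrak e$. Integrating (22) over the truncated cone and using (29), we get
$$\mathcal E(t)\le C\mathcal A\int_0^t\big(\mathcal E+\mathcal N\mathcal E^{1/2}\big)\,dt'\quad\text{for a.e. }t\le2^{-j}.$$
Since $2^{-j}\mathcal A=1/j$, it follows that $\|v-\bar v\|_{L^2(\mathcal K_t)}\le C\mathcal N/j$ for these $t$.

Because $\int u\,\partial_{x_1}\varphi\,dx=0$, for large $j$ we obtain
$$\|\operatorname{div}v(t)\|_\infty\|\varphi\|_1\ge\int v\cdot\nabla\varphi\,dx=\|\nabla\varphi\|_2^2+\int(v-\bar v)\cdot\nabla\varphi\,dx\ge c\,\mathcal N^2 .$$
By (28), $\|\operatorname{div}v(t)\|_\infty\ge c\,2^j/j$ for a.e. $t\le2^{-j}$. Applying this on each interval $(2^{-j-1},2^{-j})$ proves the theorem. ∎
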